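\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Rat}{\mathbb Q}
\newcommand{\Tor}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathrm K}
\newcommand{\CC}{\mathrm C}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\mdim}{\operatorname{mdim}}

\begin{document}

\title{On flip conjugacy and crossed products of positive mean dimension}
\author{Claude}
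\date{Autonomous unpublished manuscript}
\keywords{Minimal Homeomorphism, Crossed Product, Rigidity, Mean Topological Dimension}
\subjclass{46L35, 46L80, 37B05}

\begin{abstract}
We construct a minimal homeomorphism $T$ of a continuum such that the crossed product
of $\sigma\times T$ determines $\sigma$ up to flip conjugacy, for every minimal
homeomorphism $\sigma$ of the Cantor set whose ergodic measures are weakly mixing.
The homeomorphisms $\sigma\times T$ all have the same positive mean dimension, and for
them isomorphism of C*-algebras, isomorphism of ordered $\K_0$-groups, and flip
conjugacy are the same relation. For actions of $\Int^d$, the C*-algebra determines
the Cantor factor up to continuous orbit equivalence, and in particular determines $d$.
\end{abstract}

\maketitle

\section{Introduction}

How much of a free and minimal dynamical system $(X,\Gamma)$ can be read from the
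C*-algebra $A=\CC(X)\rtimes\Gamma$, when the subalgebra $\CC(X)$ is not given?
Elliott and Niu \cite{EN-C} asked this about the small boundary property, and they
suggested that the answer is tied to uniqueness of Cartan subalgebras.
For $\Gamma=\Int^d$ their question has since been answered: the radius of comparison of
$A$ is half of the mean dimension (\cite{OAI} for $d=1$, and \cite{EN-rc} for all $d$,
indeed for all actions with the properties (URP) and (COS)). So $A$ determines the mean
dimension, and hence whether the small boundary property holds.

Most other general results describe what $A$ forgets. The C*-algebra of a minimal
homeomorphism of mean dimension zero is $\mathcal Z$-absorbing \cite{EN-MD0}, and so is
classified by K-theory and traces. For a Cantor system it records exactly the strong orbit
equivalence class \cite{GPS}, which does not determine the entropy \cite{BH, Ormes}.
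Under the small boundary property, the Cartan pair completed in the uniform trace norm
depends only on the simplex of invariant measures \cite{EN-Cartan}. For von Neumann
algebras, theorems which recover an action from its crossed product \cite{Popa} need
non-amenable groups, by \cite{Connes}.

The purpose of this paper is to show that, in positive mean dimension, the C*-algebra can
remember the whole system. Recall that two homeomorphisms are flip conjugate if one is
conjugate to the other or to its inverse.

\begin{thm}[Corollary \ref{flip}]\label{intro-thm}
There is a minimal homeomorphism $T$ of a compact connected metrizable space $X$ with the
following property. Let $\sigma$ and $\sigma'$ be minimal homeomorphisms of Cantor sets $Y$
and $Y'$, all of whose ergodic invariant measures are weakly mixing. Then $\sigma\times T$
and $\sigma'\times T$ are minimal, and the following are equivalent:
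\begin{enumerate}
\item $\CC(Y\times X)\rtimes\Int\cong\CC(Y'\times X)\rtimes\Int$;
\item the ordered $\K_0$-groups of these algebras are isomorphic, preserving the class of the unit;
\item $\sigma$ and $\sigma'$ are flip conjugate;
\item $\sigma\times T$ and $\sigma'\times T$ are flip conjugate.
\end{enumerate}
\end{thm}

Thus these simple nuclear C*-algebras know the entropy of $\sigma$ and the spectrum of each
of its invariant measures. If two of them are isomorphic, then so are their Cartan pairs,
and no passage to the trace norm is needed. Any description of
$\CC(X)\rtimes\Int$ up to isomorphism which is to cover positive mean dimension must
therefore contain the flip conjugacy problem for these Cantor systems. This may be compared
with \cite{ELN}, where certain Villadsen algebras are classified by K-theory and the radius
of comparison. Weak mixing is used only to ensure disjointness from a torus rotation; by
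varying the rotation one covers every uniquely ergodic minimal Cantor system.
There is also a version for $\Int^d$ (Theorem \ref{main}), in which the Cantor factor is
recovered up to continuous orbit equivalence.

The system $X$ is a subshift over a torus rotation, in which some coordinates are free and
the others are prescribed. The $\K_0$-group of the crossed product has one summand for each
shape of a finite set of free coordinates. We choose the alphabet so that the size of the
finite set can be read from divisibility. The one-point classes then form a copy of the
locally constant functions on $Y$, and the two-point classes sit on the arrows of the
transformation groupoid. To locate these classes we use the order. The size of a projection
which makes a whole subgroup positive (Definition \ref{defn-width}) turns out to be the measure
of the part of $Y$ which the subgroup involves. This recovers first the clopen sets of $Y$, and
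then the arrows.

Several ingredients are borrowed. Minimal subshifts with free and prescribed coordinates are
due to Lindenstrauss and Weiss \cite{LW}. The Chern class obstruction is that of Villadsen
\cite{Vill}; it was carried over to crossed products by Giol and Kerr \cite{GK}, whose examples
are the closest to ours, and by Hirshberg and Phillips \cite{HP}. The splitting of K-theory over
finite subsets is familiar from Bernoulli shifts \cite{CEKN}, and the divisibility argument uses
Baer's types \cite{Baer}. The last step for $d=1$ is a theorem of Boyle. The new part is the
reconstruction of the groupoid from the ordered group.

The rigidity proved here holds within the class of products described above. We do not claim
that these homeomorphisms are determined by their C*-algebras among all minimal homeomorphisms.

\section{Preliminaries and notation}

Throughout, $\Gamma=\Int^d$ with $d\geq1$, $\abs{\gamma}$ is the supremum norm, and
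$\Lambda_L=\{\gamma:\abs\gamma\leq L\}$. Haar probability measure on a torus is denoted by $\Leb$.

\subsection{Ordered K-theory and comparison}

Let $A$ be a unital simple nuclear stably finite C*-algebra. The states of the ordered group
$(\K_0(A),[1])$ are exactly those given by tracial states \cite{BR, Haagerup}. For $g\geq0$ in
$\K_0(A)$, put $\norm g=\max_\tau\tau(g)$.

\begin{defn}\label{defn-width}
Put
\begin{align*}
I(A)&=\{\zeta\in\K_0(A):\tau(\zeta)=0\text{ for all tracial states }\tau\},\\
I_0(A)&=\{\zeta\in\K_0(A):-g\leq\zeta\leq g\text{ for all }g>0\}.
\end{align*}
The \emph{width} of a subgroup $H\subseteq I(A)$ is
$$\wid(H)=\inf\{\norm g: g\in\K_0(A),\ g+\xi\geq0\text{ for all }\xi\in H\}.$$
\end{defn}

All three depend only on the ordered group with its unit. We write $\precsim$ for Cuntz
subequivalence. We shall use the following observation: if $P,Q,e$ are projections and $a$ is
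a positive element with $Q\precsim P\oplus a$ and $a\precsim e$, then $[e]+[P]-[Q]\geq0$.

\begin{thm}[\cite{TW, Szabo, Winter, Rordam}]\label{comparison}
Let $B$ be the crossed product of a free minimal action of $\Int^d$ on a finite-dimensional
compact metrizable space. Then $B$ is $\mathcal Z$-absorbing. Consequently, if $a,b$ are
positive matrices over $B$ with $\mathrm d_\tau(a)<\mathrm d_\tau(b)$ for all $\tau$, then
$a\precsim b$; and a class in $\K_0(B)$ which is strictly positive on all traces is positive.
\end{thm}

\subsection{Cantor systems}

By a \emph{Cantor system} we mean a free minimal action of $\Gamma$ on a Cantor set $Y$. The
letter $\mu$ always denotes an invariant probability measure on $Y$. For a clopen set $E$, put
$\norm E=\max_\mu\mu(E)$. By minimality $\min_\mu\mu(E)>0$ if $E\neq\varnothing$, so
\begin{equation}\label{strict}
E\subsetneq E'\quad\Longrightarrow\quad\norm E<\norm{E'}.
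\end{equation}
There are clopen Rokhlin towers of arbitrarily large height whose complement is uniformly small
for all $\mu$ \cite[Theorem 3.13]{KS}. Choosing a suitable proportion of the levels, one finds,
for any $0\leq r<r'$, a continuous function $u:Y\to\{0,1,2,\dots\}$ with
\begin{equation}\label{rokhlin}
r<\mu(u)<r'\quad\text{for all }\mu.
\end{equation}
We regard $u$ as a projection in a matrix algebra over $\CC(Y)$.

Cantor systems $(Y,\Gamma)$ and $(Y',\Gamma')$ are \emph{continuously orbit equivalent} if there
is a homeomorphism $h:Y\to Y'$ such that $h(\gamma y)=c(\gamma,y)h(y)$ for a continuous map
$c:\Gamma\times Y\to\Gamma'$, and the same holds for $h^{-1}$.

\begin{thm}[Boyle; see {\cite[Theorem 2.4]{GPS}}]\label{Boyle}
Continuously orbit equivalent minimal homeomorphisms of the Cantor set are flip conjugate.
\end{thm}

A \emph{rotation} is an injective homomorphism $\alpha:\Gamma\to\Tor^2$ with dense image; it acts
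on $\Tor^2$ by translation.

\begin{defn}\label{defn-disjoint}
A Cantor system $(Y,\Gamma)$ is \emph{disjoint from} $\alpha$ if every invariant probability measure
on $Y\times\Tor^2$ has the form $\mu\times\Leb$.
\end{defn}

In this case all invariant measures have full support, so $Y\times\Tor^2$ is minimal.

\begin{lem}\label{disjoint}
If all ergodic measures of $(Y,\Gamma)$ are weakly mixing, then $(Y,\Gamma)$ is disjoint from every
rotation. If $(Y,\Gamma)$ is uniquely ergodic, it is disjoint from almost every rotation.
\end{lem}

\begin{proof}
It is enough to consider an ergodic measure on $Y\times\Tor^2$; its marginal $\mu$ is ergodic.
The conditional expectation onto $Y$ of a nontrivial character $\chi$ of $\Tor^2$ is zero or is an
eigenfunction with the nontrivial eigenvalue $\chi\circ\alpha$. If it is zero for all $\chi$, the
measure is $\mu\times\Leb$. A weakly mixing measure has no nontrivial eigenvalues, and any measure
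has only countably many.
\end{proof}

\subsection{A solenoidal sphere}

Let $v_p$ be the $p$-adic valuation, and put
$$G_k=\{q\in\Rat:v_p(q)\geq-2k\text{ for all primes }p\},\qquad G=G_1.$$
Multiplication identifies $G^{\otimes k}$ with $G_k$. Let $\Sigma$ be the inverse limit of
$2$-spheres in which the $j$th bonding map is the suspension of $z\mapsto z^{p_j^2}$, where $p_j$ is
the $j$th prime. So $\Sigma$ is the suspension of a solenoid, and it is path connected. Let $*$ be
one of its poles. Then $\K^1(\Sigma)=0$ and $\widetilde\K^0(\Sigma)=G\beta$, where $\beta$ is the
Bott class of the first sphere. For a finite set $W$,
$$\K^0(\Sigma^W)=\Int\oplus\bigoplus_{\varnothing\neq S\subseteq W}G_{\abs S}\,\beta_S,
\qquad\beta_S=\prod_{i\in S}\beta_i.$$
Given a rational-valued function $c$ on the nonempty subsets of $W$, define
\begin{equation}\label{defn-Ch}
\mathrm{Ch}(c,W)=\sum_{\mathcal P}\ \prod_{S\in\mathcal P}(-1)^{\abs S-1}(\abs S-1)!\;c(S),
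\end{equation}
where $\mathcal P$ runs over the partitions of $W$.

\begin{lem}\label{chern}
\begin{enumerate}
\item If $r+\sum_Sc(S)\beta_S$ is the class of a vector bundle on $\Sigma^W$ and
$\mathrm{Ch}(c,W)\neq0$, then $r\geq\abs W$.
\item Every class of rank $\abs W$ on $\Sigma^W$, or on the smash power $\Sigma^{\wedge W}$, is the class
of a vector bundle.
\end{enumerate}
\end{lem}

\begin{proof}
The rational \v Cech cohomology of $\Sigma^W$ is $\Rat[x_i:i\in W]/(x_i^2)$, and
$\mathrm{ch}(\beta_S)=x_S:=\prod_{i\in S}x_i$. The logarithm of the total Chern class is
$\sum_{k\geq1}(-1)^{k-1}(k-1)!\,\mathrm{ch}_k$. Hence the total Chern class in (1) is
$$\prod_S\bigl(1+(-1)^{\abs S-1}(\abs S-1)!\,c(S)x_S\bigr),$$
and the Chern class of index $\abs W$ is $\mathrm{Ch}(c,W)x_W$. It vanishes for a bundle of smaller
rank. For (2), both spaces are inverse limits of finite complexes of dimension $2\abs W$, and on such a
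complex every class of rank $\abs W$ is represented by a bundle.
\end{proof}

\section{A minimal system on a continuum}\label{sec-X}

Fix a rotation $\alpha$. Choose a closed nowhere dense set $C=-C\subseteq\Tor$ of measure
$\lambda>1/2$, and put
$$D=(C\times\Tor)\cup(\Tor\times\{0\})\subseteq\Tor^2.$$
This set is closed, nowhere dense, symmetric, of measure $\lambda$, and \emph{connected}. For a finite
set $S\subseteq\Gamma$, write $D_S=\{t:t+\alpha(S)\subseteq D\}$. Note that
$\Leb(D_{\{0,\gamma\}})\geq2\lambda-1>0$.

We next define a continuous function $\theta:\Tor^2\setminus D\to\Sigma$. List as a sequence all
triples $(U_i,S_i,(z_{i,\gamma})_{\gamma\in S_i})$, where $U_i$ belongs to a countable basis of $\Tor^2$,
$S_i\subseteq\Gamma$ is finite, $U_i\cap D_{S_i}\neq\varnothing$, and the $z_{i,\gamma}$ belong to a
countable dense subset of $\Sigma$. Inductively choose $t_i\in U_i$ such that
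\begin{itemize}
\item $t_i+\alpha(\gamma)$ is within $1/i$ of $D$ for $\gamma\in S_i$;
\item the orbits of the points $\pm t_i$, $i\geq1$, are all distinct and miss $D$.
\end{itemize}
This is possible, since the first condition holds near a point of $U_i\cap D_{S_i}$, and the second
excludes a meagre set at each step. The points $\pm(t_i+\alpha(\gamma))$, $\gamma\in S_i$, are distinct and
accumulate only on $D$. Choose mutually disjoint closed discs
$\Delta_1,\Delta_2,\ldots\subseteq\Tor^2\setminus D$ centred at these points, with radii tending to zero,
and with equal radii at opposite points. On the discs centred at $\pm(t_i+\alpha(\gamma))$, let $\theta$
be a function of the radius which follows a path from $*$ on the boundary to $z_{i,\gamma}$ at the
centre. Put $\theta=*$ outside the discs. We choose the paths so that $\theta(-t)=\theta(t)$.

\begin{defn}\label{defn-X}
Let
$$X=\{(t,x)\in\Tor^2\times\Sigma^\Gamma:x_\gamma=\theta(t+\alpha(\gamma))
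\text{ whenever }t+\alpha(\gamma)\notin D\},$$
with the action $\gamma(t,x)=(t+\alpha(\gamma),(x_{\delta+\gamma})_{\delta})$.
\end{defn}

\begin{prop}\label{prop-X}
The space $X$ is compact and connected, and the action is conjugate to its composition with
$\gamma\mapsto-\gamma$. The one-point fibres of $X\to\Tor^2$ are dense in $X$. The action on $X$ is free and
minimal, and so is the action on $Y\times X$ for every Cantor system $Y$ disjoint from $\alpha$.
\end{prop}

\begin{proof}
The set $X$ is closed, and its fibres over $\Tor^2$ are powers of $\Sigma$, so it is connected. The map
$(t,x)\mapsto(-t,(x_{-\delta})_\delta)$ reverses the action.

Let $(t,x)\in X$ and a finite set $J\subseteq\Gamma$ be given, and put
$S=\{\gamma\in J:t+\alpha(\gamma)\in D\}$. On a small basic neighbourhood $U$ of $t$, the value
$\theta(\,\cdot+\alpha(\gamma))$ is defined and close to $x_\gamma$ for $\gamma\in J\setminus S$. Take $i$
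with $U_i=U$, $S_i=S$, and $z_{i,\gamma}$ close to $x_\gamma$ for $\gamma\in S$. The fibre over $t_i$ is a single
point, and its coordinates in $J$ are close to those of $x$. So the one-point fibres are dense.

A nonempty closed invariant subset of $X$, or of $Y\times X$, maps onto the minimal system $\Tor^2$, or
$Y\times\Tor^2$. It therefore contains every one-point fibre, and is the whole space. Freeness holds because
$\alpha$ is injective.
\end{proof}

\section{The $\K_0$-group}

In this section and the next two, $(Y,\Gamma)$ is a Cantor system disjoint from $\alpha$, and
$$\Omega=Y\times\Tor^2,\qquad B=\CC(\Omega)\rtimes\Gamma\ \subseteq\ A=\CC(Y\times X)\rtimes\Gamma.$$
Theorem \ref{comparison} applies to $B$. Its traces are given by the measures $\mu\times\Leb$, and each of
them extends to $A$. For $\omega=(y,t)\in\Omega$, put
$$\Gamma_\omega=\{\gamma:t+\alpha(\gamma)\in D\}.$$
The fibre of $Y\times X$ over $\omega$ is $\Sigma^{\Gamma_\omega}$.

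The closed sets $D^{(m)}=D\cup\bigcup_{i>m}\Delta_i$ decrease to $D$. For a closed set $D'\subseteq\Tor^2$,
put
$$X_*(D')=\{(t,x)\in\Tor^2\times\Sigma^\Gamma:x_\gamma=*\text{ whenever }t+\alpha(\gamma)\notin D'\}.$$
Define an equivariant map $\pi^{(m)}:X\to X_*(D^{(m)})$ by changing $x_\gamma$ to $*$ whenever
$t+\alpha(\gamma)\in\Delta_1\cup\dots\cup\Delta_m$. It is continuous, because $\theta=*$ on the boundaries of the
discs. Its $\gamma$-coordinate is denoted by $\pi^{(m)}_\gamma:X\to\Sigma$.

\begin{lem}\label{K-space}
There is an equivariant decomposition
$$\K^*(Y\times X)=\K^*(\Omega)\oplus\bigoplus_SM^*_S,\qquad M_S^*=\K^*(Y\times D_S)\otimes G_{\abs S},$$
where $S$ runs over the nonempty finite subsets of $\Gamma$, and $\Gamma$ permutes the summands $M_S^*$ by
translation. The group $M_S^0$ consists of the locally constant functions $Y\times D_S\to G_{\abs S}$.
\end{lem}

\begin{proof}
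Define $X^{(m)}$ as in Definition \ref{defn-X}, with $D^{(m)}$ in place of $D$. These spaces decrease to $X$, and
the formula for $\pi^{(m)}$ gives an equivariant homeomorphism $X^{(m)}\to X_*(D^{(m)})$. The inclusion
$X^{(m+1)}\subseteq X^{(m)}$ becomes the map $X_*(D^{(m+1)})\to X_*(D^{(m)})$ which inserts the values of $\theta$
over $\Delta_{m+1}$. Sliding these values back along their path to $*$ gives a homotopy to the inclusion map. By
continuity of K-theory, the maps $\pi^{(m)}$ therefore induce an equivariant isomorphism
$$\K^*(Y\times X)\cong\varinjlim\K^*(Y\times X_*(D^{(m)}))=\K^*(Y\times X_*(D)).$$

The space $Y\times X_*(D)$ is the inverse limit of its images in $\Omega\times\Sigma^J$, with $J$ finite. On such an
image, setting one coordinate equal to $*$ is a retraction, and these retractions commute. The resulting split exact
sequences decompose the K-theory into summands indexed by the subsets $S\subseteq J$. The summand for $S=\varnothing$
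is $\K^*(\Omega)$, and the summand for $S\neq\varnothing$ is the K-theory of the locally compact space
$Y\times D_S\times(\Sigma\setminus\{*\})^S$. By the K\"unneth formula this is $M_S^*$.

Finally, $D_S$ is a proper compact subset of $\Tor^2$. It is a decreasing intersection of proper subpolyhedra, each
homotopy equivalent to a graph. Hence $\K^0(D_S)=\CC(D_S,\Int)$.
\end{proof}

We record the classes explicitly. Let $F\subseteq Y$ and $V\subseteq D_S$ be clopen, and let $q\in G_{\abs S}$. For large
$m$, the set $V$ is the intersection of $D_S$ with a clopen subset $V^{(m)}$ of $D^{(m)}_S$, and we may take the
$V^{(m)}$ to decrease to $V$. Then $q1_{F\times V}\in M_S^0$ is the pull-back of $q\beta_S$ under the continuous map
\begin{equation}\label{explicit}
Y\times X\to\Sigma^{\wedge S},\qquad
\begin{cases}(\pi^{(m)}_\gamma)_{\gamma\in S}&\text{over }F\times V^{(m)},\\ *&\text{elsewhere}.\end{cases}
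\end{equation}
In particular, an element $c\in M^0_S$ restricts on the fibre over $\omega$ to $c(\omega)\beta_S$ if
$S\subseteq\Gamma_\omega$, and to zero otherwise.

\begin{defn}
Let $M$ be the group of functions $\kappa(\omega,S)\in G_{\abs S}$, defined for $\omega\in\Omega$ and nonempty finite
$S\subseteq\Gamma_\omega$, such that
\begin{enumerate}
\item $\kappa(\,\cdot\,,S)$ is locally constant on $Y\times D_S$;
\item $\kappa(\gamma\omega,S)=\kappa(\omega,S+\gamma)$;
\item $\kappa(\,\cdot\,,S)=0$ whenever the diameter of $S$ exceeds some constant, called a \emph{range} of $\kappa$.
\end{enumerate}
We put $\kappa(\omega,S)=0$ if $S\not\subseteq\Gamma_\omega$.
\end{defn}

Since $\Gamma$ acts freely on its nonempty finite subsets, summing over translates identifies the coinvariants of
$\bigoplus_SM^0_S$ with $M$.

\begin{thm}\label{K-algebra}
The natural maps give $\K_0(A)=\K_0(B)\oplus M$, and $I(A)=I(B)\oplus M$.
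\end{thm}

\begin{proof}
Let $A_j$ and $B_j$ be the crossed products by $\Int^j\subseteq\Gamma$, and let $M^*_{(j)}$ be the $\Int^j$-coinvariants of
$\bigoplus_SM^*_S$. We claim that $\K_*(B_j)\oplus M^*_{(j)}\to\K_*(A_j)$ is an isomorphism. For $j=0$ this is
Lemma \ref{K-space}. The next generator $e$ permutes the summands of $M^*_{(j)}$ freely, so $1-e$ is injective on
$M^*_{(j)}$ with cokernel $M^*_{(j+1)}$. The claim for $j+1$ follows from the Pimsner--Voiculescu sequences \cite{PV} for
$B_j$ and $A_j$ and the five lemma.

Elements of $M$ come from classes of rank zero on $Y\times X$, so all traces vanish on them. This gives the second formula.
\end{proof}

For $\kappa\in\K_0(A)$, we denote its component in $\K_0(B)$ by $\kappa_0$, and we call the values $\kappa(\omega,S)$ of its
component in $M$ the \emph{coefficients} of $\kappa$. They form a finite set of rational numbers. Each function
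$\kappa(\,\cdot\,,S)$ depends on $y$ only through a finite clopen partition of $Y$. So the phrase ``almost everywhere'',
which refers to $\mu\times\Leb$, has the same meaning for all $\mu$ when applied to coefficients.

As $D$ is connected, the one-point coefficients do not depend on $t\in D$:
$$\kappa((y,t),\{0\})=\kappa^{(1)}(y),\qquad\kappa^{(1)}\in\CC(Y,G).$$
Here $G$ is discrete. We identify $\CC(Y,G)$ with the subgroup of $M$ whose other coefficients vanish. For $E$ clopen,
$\CC(E,G)$ denotes the functions supported in $E$. For a clopen set $F\subseteq Y$ and $\gamma\neq0$, let
$$\eta_{F,\gamma}\in M$$
be the image of the function $1_{F\times D_{\{0,\gamma\}}}\in M^0_{\{0,\gamma\}}$. It is additive in $F$. If $F\neq\varnothing$,
its two-point coefficients do not vanish almost everywhere.

\section{Some positivity lemmas}

Functions on $\Tor^2$ and on $Y$ will be regarded as elements of $B$.

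\begin{lem}\label{null}
If $\zeta\in I(A)$ and all coefficients of $\zeta$ vanish almost everywhere, then $\zeta\in I_0(A)$.
\end{lem}

\begin{proof}
We first show that each $g>0$ in $\K_0(A)$ dominates $[1_F]$ for some nonempty clopen $F\subseteq Y$. A projection representing
$g$ Cuntz dominates a nonzero diagonal entry $e\in A_+$. Scale $e$ so that $\norm{\mathbb E(e)}=1$, where $\mathbb E$ is the
canonical expectation, and choose a finite Fourier sum $e_0$ within $1/8$ of $e$. By freeness there is a positive contraction
$f\in\CC(Y\times X)$, equal to $1$ at a maximum point of $\mathbb E(e)$, with $fe_0f=f\mathbb E(e_0)f$. Then
$0\neq(f\mathbb E(e)f-1/2)_+\precsim e$. Since one-point fibres are dense, the open support of this function contains the preimage
of a nonempty open subset of $\Omega$. So $e$ Cuntz dominates a nonzero element of $\CC(\Omega)_+$, and hence, by
Theorem \ref{comparison}, a small projection $1_F$.

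Now $\pm\zeta$ is a finite sum of an element of $I(B)$ and of classes $q1_{F'\times V}\in M^0_S$ with $\Leb(V)=0$. Dividing $F$
into one nonempty clopen piece for each term, we need only show that $[1_F]+\zeta\geq0$ when $\zeta$ is a single such term. For
$\zeta\in I(B)$ this follows from Theorem \ref{comparison}.

Let $\zeta=q1_{F'\times V}$, and put $r=\abs S$. Choose $\varphi\in\CC(\Tor^2)_+$ whose open support $U$ contains $V$ and satisfies
$r\Leb(U)<\min_\mu\mu(F)$. Then $\varphi^{\oplus r}\precsim1_F$. Choose $m$ with $V^{(m)}\subseteq U$. By Lemma \ref{chern}, the class
$r+q\beta_S$ is that of a bundle on $\Sigma^{\wedge S}$; choose $r$ sections of it which are independent at the base point. Pulling
back by \eqref{explicit}, we obtain a bundle $P$ with $\zeta=[P]-[1_r]$, having $r$ sections which are independent wherever
$\varphi=0$. Hence $1_r\precsim P\oplus\varphi^{\oplus r}$, and so $[1_F]+\zeta\geq0$.
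\end{proof}

\begin{lem}\label{upper}
Let $E,F\subseteq Y$ be clopen and let $\gamma\neq0$. Assume that $F\cap\gamma F=\varnothing$ and $F\cup\gamma F\subseteq E$. Then
$$\wid\bigl(\CC(E,G)+G_2\,\eta_{F,\gamma}\bigr)\leq\lambda\norm E.$$
\end{lem}

\begin{proof}
Let $\eps>0$. Choose $\varphi\in\CC(\Tor^2)_+$ whose open support $U$ contains $D$ and has measure less than $\lambda+\eps$. Choose $m$
with $D^{(m)}\subseteq U$. By \eqref{rokhlin} there is $u$ with
$$(\lambda+\eps)\norm E<\mu(u)<(\lambda+\eps)\norm E+\eps\quad\text{for all }\mu,$$
and then $1_E\varphi\precsim u$ by Theorem \ref{comparison}. It suffices to show that $[u]+\xi\geq0$ for each
$\xi=f+q\eta_{F,\gamma}$ with $f\in\CC(E,G)$ and $q\in G_2$.

Put $E_0=E\setminus(F\cup\gamma F)$. Translate the part of $f$ over $\gamma F$ back to $F$. Then $\xi$ is the image of the class in
$\K^0(Y\times X)$ which is zero outside $(E_0\cup F)\times X$ and is given on $\{y\}\times X$ by
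\begin{align*}
&(\pi^{(m)}_0)^*\bigl(f(y)\beta\bigr)&&\text{for }y\in E_0,\\
&(\pi^{(m)}_0,\pi^{(m)}_\gamma)^*\bigl(f(y)\beta_0+f(\gamma y)\beta_\gamma+q\beta_0\beta_\gamma\bigr)&&\text{for }y\in F.
\end{align*}
By Lemma \ref{chern}, this class is $[P]-[Q]$, where $Q=1_{E_0}\oplus1_F\oplus1_F$, and where $P$ is pulled back, locally in $y$, from a
line bundle on $\Sigma$ in the first case and from a bundle of rank two on $\Sigma\times\Sigma$ in the second.

The line bundle has a section which is nonzero at $*$, and $\pi^{(m)}_0=*$ wherever $\varphi=0$. So
$1_{E_0}\precsim1_{E_0}P\oplus1_{E_0}\varphi$.

A bundle of rank two on $\Sigma$ has a nowhere vanishing section, with any prescribed nonzero value at $*$. So the bundle on
$\Sigma\times\Sigma$ has sections $s_0,s_1$ such that $s_0$ does not vanish on $\{*\}\times\Sigma$, $s_1$ does not vanish on
$\Sigma\times\{*\}$, and $s_0,s_1$ are independent at $(*,*)$. Put $\varphi'(t)=\varphi(t+\alpha(\gamma))$. Over $F\times X$ the bundle map
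$$(z_0,z_1)\longmapsto(z_0s_0+z_1s_1,\ z_0\varphi,\ z_1\varphi')$$
is injective at each point, as one checks in the four cases according to which of $\varphi,\varphi'$ vanish. Thus
$1_F\oplus1_F\precsim1_FP\oplus1_F\varphi\oplus1_F\varphi'$.

In $A$, the element $1_F\varphi'$ is unitarily equivalent to $1_{\gamma F}\varphi$. Adding up, $Q\precsim P\oplus1_E\varphi$, and so
$[u]+\xi\geq0$.
\end{proof}

\section{An obstruction to positivity}

\begin{lem}\label{obstruction}
Let $\kappa\geq0$ in $\K_0(A)$, and let $\eps>0$. For all sufficiently large $L$, all $\omega\in\Omega$, and all
$W\subseteq\Gamma_\omega\cap\Lambda_L$,
$$\mathrm{Ch}(\kappa(\omega,\cdot\,),W)\neq0\quad\Longrightarrow\quad\abs W\leq(\norm\kappa+\eps)\abs{\Lambda_L}.$$
\end{lem}

\begin{proof}
By \eqref{rokhlin}, choose $u$ with $\norm\kappa<\mu(u)<\norm\kappa+\eps/2$ for all $\mu$. By Theorem \ref{comparison},
$[u]-\kappa_0\geq0$. Adding this class to $\kappa$ does not change the coefficients. The sum is positive, and it is the image of a class
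$$[P]-[Q]\in[u]+\bigoplus_SM^0_S\subseteq\K^0(Y\times X),$$
where $P,Q\in\mathrm M_r(\CC(Y\times X))$ are projections. After adding a trivial projection to both $P$ and $Q$, we may assume that
$Q\precsim P$ over $A$. Approximating a partial isometry by a finite Fourier sum, we obtain a finite Fourier sum $v=PvQ$ such that
$v^*v$ is invertible in $Q\mathrm M_r(A)Q$.

Choose $\rho$ such that the Fourier support of $v$ lies in $\Lambda_\rho$, and such that the components of $[P]$ and $[Q]$ in $M^0_S$ vanish
unless $S\subseteq\Lambda_\rho$. Consider the representations of $A$ on $\ell^2(\Gamma)$ associated with the orbits of the points of
$Y\times X$. The matrix entries of $v$ depend continuously on the point, and so $v$ defines an injective map of bundles
$$\bigoplus_{\gamma\in\Lambda_{L+\rho}}\gamma^*Q\longrightarrow\bigoplus_{\gamma\in\Lambda_{L+2\rho}}\gamma^*P$$
over $Y\times X$. Its cokernel $\mathcal E$ has class
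$$\sum_{\gamma\in\Lambda_{L+\rho}}\gamma^*([P]-[Q])+\sum_{\gamma\in\Lambda_{L+2\rho}\setminus\Lambda_{L+\rho}}\gamma^*[P].$$
The rank of $\mathcal E$ over $(y,t)$ is at most
$\sum_{\gamma\in\Lambda_{L+\rho}}u(\gamma y)+r\abs{\Lambda_{L+2\rho}\setminus\Lambda_{L+\rho}}$. For large $L$ this is at most
$(\norm\kappa+\eps)\abs{\Lambda_L}$, uniformly in $y$, because every limit of empirical measures along the boxes is invariant.

Embed $\Sigma^W$ in the fibre $\Sigma^{\Gamma_\omega}$ by setting the other coordinates equal to $*$. Only translates by elements of
$\Lambda_{L+\rho}$ contribute to the component of a set $S\subseteq\Lambda_L$. Hence
$$[\mathcal E|_{\Sigma^W}]=\operatorname{rank}\mathcal E+\sum_{\varnothing\neq S\subseteq W}\kappa(\omega,S)\beta_S,$$
and the assertion follows from Lemma \ref{chern}.
\end{proof}

\begin{cor}\label{I0}
The set $I_0(A)$ consists exactly of the elements of $I(A)$ whose coefficients vanish almost everywhere. In particular it is a subgroup.
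\end{cor}

\begin{proof}
One inclusion is Lemma \ref{null}. Let $\zeta\in I_0(A)$. There are nonempty clopen sets $F$ with $\norm F$ arbitrarily small, and
$-[1_F]\leq\zeta\leq[1_F]$. So $\zeta\in I(A)$.

Suppose that $\zeta(\,\cdot\,,S)$ does not vanish almost everywhere, and take such a set $S$ of least cardinality, with $0\in S$. Then
$\zeta(\,\cdot\,,S)$ is nowhere zero on a set $O\times V$, where $O$ is nonempty and clopen and $\Leb(V)>0$. Let $\rho$ be a range of $\zeta$.
Shrinking $O$, we may assume that $\gamma O\cap O=\varnothing$ for $0<\abs\gamma\leq3\rho$. Let $W_\omega$ be the union of the sets $S+\gamma$ with
$\gamma\in\Lambda_{L-\rho}$ and $\gamma\omega\in O\times V$. These translates are disjoint and more than $\rho$ apart. For almost every $\omega$, the
coefficients of $[1_F]+\zeta$ vanish on all sets smaller than $S$. So exactly one partition contributes to \eqref{defn-Ch}, and
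$\mathrm{Ch}(([1_F]+\zeta)(\omega,\cdot\,),W_\omega)\neq0$. The integral of $\abs{W_\omega}$ is
$\abs S\,\abs{\Lambda_{L-\rho}}\,\mu(O)\Leb(V)$. Lemma \ref{obstruction} now gives $\norm F\geq\mu(O)\Leb(V)$ for every nonempty clopen $F$, which is
absurd.
\end{proof}

In the next proposition, the class $g$ in the definition of width may have arbitrary coefficients, and these could cancel the Chern classes we wish
to detect. We prevent this by working $p$-adically, with $p$ chosen after $g$.

\begin{prop}\label{lower}
Let $\xi,\eta\in I(A)$ with $\eta^{(1)}=0$. Put $a=\xi^{(1)}$ and $E=\supp a$. Let $H\subseteq I(A)$ be a subgroup which contains, for every
sufficiently large prime $p$, an element $\kappa_p$ with $p^3\kappa_p=p\xi+\eta$. Then
$$\wid(H)\geq\lambda\norm E.$$
The inequality is strict if the function
\begin{equation}\label{defn-s}
s(\omega)=\sum_{\gamma:\ \gamma y\in E}\frac{\eta(\omega,\{0,\gamma\})}{a(\gamma y)},\qquad\omega=(y,t)\in(Y\setminus E)\times D,
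\end{equation}
is nonzero on a set of positive measure.
\end{prop}

\begin{proof}
Let $\rho$ be a range of both $\xi$ and $\eta$. If the last hypothesis holds, choose a nonempty clopen set $O\subseteq Y\setminus E$ and a Borel set
$V\subseteq D$ with $\Leb(V)>0$, such that $s$ is nowhere zero on $O\times V$, and $\gamma O\cap O=\varnothing$ for $0<\abs\gamma\leq2\rho$. Otherwise take
$O=V=\varnothing$. Let $g$ be such that $g+H\geq0$. We shall prove that
\begin{equation}\label{goal}
\norm g\geq\lambda\mu(E)+\mu(O)\Leb(V)\quad\text{for all }\mu.
\end{equation}
Since $O$ and $V$ do not depend on $g$, this proves both assertions.

The coefficients of $g,\xi,\eta$ and the values of $s$ form a finite subset of $\Rat$. Fix a large prime $p$ for which all nonzero members of this
set are $p$-adic units. Put $\kappa=g+\kappa_p$. Then $\kappa\geq0$, $\norm\kappa=\norm g$, and the coefficients of $\kappa$ are
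$$\kappa(\omega,S)=g(\omega,S)+p^{-2}\xi(\omega,S)+p^{-3}\eta(\omega,S).$$
Fix $\omega=(y,t)$ and $L$, and let $W=W_{\mathrm{in}}\sqcup W_{\mathrm{out}}$, where
$$W_{\mathrm{in}}=\{\gamma\in\Lambda_L:\gamma\omega\in E\times D\},\qquad W_{\mathrm{out}}=\{\gamma\in\Lambda_{L-\rho}:\gamma\omega\in O\times V\}.$$
For $S\subseteq W$, put $n(S)=2\abs{S\cap W_{\mathrm{in}}}+\abs{S\cap W_{\mathrm{out}}}$. We claim that $p^{n(S)}\kappa(\omega,S)$ is always $p$-integral, and
that modulo $p$ it equals
$$\begin{cases}
a(\gamma y)&\text{if }S=\{\gamma\}\subseteq W_{\mathrm{in}},\\
\eta(\omega,S)&\text{if }S\text{ consists of one point of }W_{\mathrm{in}}\text{ and one of }W_{\mathrm{out}},\\
0&\text{otherwise.}
\end{cases}$$
The first two cases are immediate, as $\eta^{(1)}=0$. If $S$ is a single point of $W_{\mathrm{out}}$, or if $S$ contains two points of $W_{\mathrm{out}}$
and so has diameter greater than $\rho$, then $\kappa(\omega,S)=g(\omega,S)$ is $p$-integral, while $n(S)\geq1$. In every remaining case $S$ contains two
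points of $W_{\mathrm{in}}$, so $n(S)\geq4$, while $v_p(\kappa(\omega,S))\geq-3$. This proves the claim.

The function $n$ is additive. So modulo $p$, the only partitions contributing to $p^{n(W)}\mathrm{Ch}(\kappa(\omega,\cdot\,),W)$ are those which pair each point
of $W_{\mathrm{out}}$ with a point of $W_{\mathrm{in}}$ at distance at most $\rho$, and leave all other points single. The $\rho$-neighbourhoods of the points of
$W_{\mathrm{out}}$ are disjoint and lie in $\Lambda_L$. The partners can therefore be chosen independently, and
$$p^{n(W)}\mathrm{Ch}(\kappa(\omega,\cdot\,),W)\equiv\prod_{\gamma\in W_{\mathrm{in}}}a(\gamma y)\prod_{\gamma\in W_{\mathrm{out}}}\bigl(-s(\gamma\omega)\bigr)\not\equiv0\pmod p.$$
By Lemma \ref{obstruction}, for each $\eps>0$ and all large $L$, we have $\abs W\leq(\norm g+\eps)\abs{\Lambda_L}$ for every $\omega$. Integrating against
$\mu\times\Leb$ gives
$$\abs{\Lambda_L}\,\lambda\mu(E)+\abs{\Lambda_{L-\rho}}\,\mu(O)\Leb(V)\leq(\norm g+\eps)\abs{\Lambda_L},$$
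and \eqref{goal} follows.
\end{proof}

\section{The rigidity theorem}

\begin{thm}\label{main}
Let $(Y,\Gamma)$ and $(Y',\Gamma')$ be Cantor systems, with $\Gamma=\Int^d$ and $\Gamma'=\Int^{d'}$, which are disjoint from rotations $\alpha$ and $\alpha'$
respectively. Let $X$ and $X'$ be any systems constructed from $\alpha$ and $\alpha'$ as in Section \ref{sec-X}, and put
$$A=\CC(Y\times X)\rtimes\Gamma,\qquad A'=\CC(Y'\times X')\rtimes\Gamma'.$$
If there is an isomorphism of ordered groups $\Phi:\K_0(A)\to\K_0(A')$ with $\Phi[1]=[1]$, then $(Y,\Gamma)$ and $(Y',\Gamma')$ are continuously orbit
equivalent. In particular $d=d'$.
\end{thm}

\begin{proof}
Objects belonging to the second system are marked with a prime. The map $\Phi$ carries $I(A)$ onto $I(A')$ and $I_0(A)$ onto $I_0(A')$, and it preserves
width.

\emph{Step 1: the number of points.} By Theorem \ref{K-algebra} and Corollary \ref{I0}, the group $\bar I=I(A)/I_0(A)$ is $M$ modulo equality almost
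everywhere. Let $\bar I_k$ be the subgroup of elements which are divisible by $p^{2k}$ for all but finitely many primes $p$. The nonzero coefficients of a
fixed element are $p$-adic units for large $p$, and for such a unit $q$, one has $q/p^{2k}\in G_{\abs S}$ exactly when $\abs S\geq k$. Hence $\bar I_k$
consists of the elements whose coefficients vanish almost everywhere on all sets with fewer than $k$ points. In particular $\bar I_1=\bar I$ and
$\bar I_1/\bar I_2=\CC(Y,G)$.

The isomorphism $\bar I\to\bar I'$ induced by $\Phi$ carries $\bar I_k$ onto $\bar I'_k$. So
$$\Phi_1:\CC(Y,G)\to\CC(Y',G),\qquad\Phi_1(f)=\Phi(f)^{(1)},$$
is an isomorphism, whose inverse is $(\Phi^{-1})_1$. Moreover, if $F\neq\varnothing$, then $\Phi(\eta_{F,\gamma})^{(1)}=0$ and the two-point coefficients of
$\Phi(\eta_{F,\gamma})$ do not vanish almost everywhere.

\emph{Step 2: the homeomorphism.} Let $f\in\CC(Y,G)$ have support $E$. For large $p$ we have $f/p^2\in\CC(E,G)$. Apply Proposition \ref{lower} with
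$H=\Phi(\CC(E,G))$, $\xi=\Phi(f)$, $\eta=0$ and $\kappa_p=\Phi(f/p^2)$, and apply Lemma \ref{upper} with $F=\varnothing$. This gives
$\lambda'\norm{\supp\Phi_1(f)}\leq\lambda\norm E$. By symmetry,
\begin{equation}\label{isometry}
\lambda'\norm{\supp\Phi_1(f)}=\lambda\norm{\supp f}.
\end{equation}
Let $f_1,f_2\in\CC(Y,G)$. For a large integer $j$, the support of $f_1+jf_2$ is $\supp f_1\cup\supp f_2$, and the same holds after applying $\Phi_1$. By
\eqref{strict} and \eqref{isometry}, it follows that
$$\supp f_1\subseteq\supp f_2\iff\supp\Phi_1(f_1)\subseteq\supp\Phi_1(f_2).$$
So $\supp f\mapsto\supp\Phi_1(f)$ is a well-defined order isomorphism between the lattices of clopen sets. By Stone duality it is induced by a homeomorphism
$h:Y\to Y'$. For every clopen set $E$,
\begin{equation}\label{spatial}
\Phi_1(\CC(E,G))=\CC(h(E),G),\qquad\lambda'\norm{h(E)}=\lambda\norm E.
\end{equation}

\emph{Step 3: the two-point classes.} Let $\gamma\neq0$, and let $F$ be clopen with $F\cap\gamma F=\varnothing$. Put $\eta'=\Phi(\eta_{F,\gamma})$. We claim that
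for almost every $\omega=(y',t')$ and all $\delta_1\neq\delta_2$ in $\Gamma'$,
\begin{equation}\label{located}
\eta'(\omega,\{\delta_1,\delta_2\})\neq0\quad\Longrightarrow\quad\delta_1y',\ \delta_2y'\in h(F\cup\gamma F).
\end{equation}
Suppose not. After translating, we find $\delta\neq0$ and a clopen set $O\subseteq Y'\setminus h(F\cup\gamma F)$ such that $\eta'(\,\cdot\,,\{0,\delta\})$ is nonzero
on a subset of $O\times D'$ of positive measure. Let $\rho$ be a range of $\eta'$, so that $\abs\delta\leq\rho$. Passing to a suitable piece of a clopen partition of
$O$, we may assume that the translates of $O$ by the elements of $\Lambda'_\rho$ are mutually disjoint.

Put $E'=Y'\setminus O$ and $E=h^{-1}(E')$. Then $F\cup\gamma F\subseteq E$. The functions $1_{E'}$ and $1_{E'}+1_{\delta O}$ both have support $E'$. Taking them in
turn as $a$ in \eqref{defn-s}, with $\eta=\eta'$, we obtain two functions on $O\times D'$ whose difference is $\frac12\eta'(\,\cdot\,,\{0,\delta\})$. So for one of the
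two choices of $a$, the function $s$ is nonzero on a set of positive measure. By \eqref{spatial}, this $a$ equals $\Phi_1(f)$ for some $f\in\CC(E,G)$. Apply
Proposition \ref{lower} with
$$H=\Phi\bigl(\CC(E,G)+G_2\,\eta_{F,\gamma}\bigr),\quad\xi=\Phi(f),\quad\eta=\eta',\quad\kappa_p=\Phi(p^{-2}f+p^{-3}\eta_{F,\gamma}).$$
Together with Lemma \ref{upper}, it gives $\lambda'\norm{E'}<\wid(H)\leq\lambda\norm E$. This contradicts \eqref{spatial}, and so \eqref{located} holds.

\emph{Step 4: the cocycle.} Fix $\gamma\neq0$ and a clopen set $F_0$ with $F_0\cap\gamma F_0=\varnothing$. Let $\rho$ be a range of $\Phi(\eta_{F_0,\gamma})$. For a
nonempty clopen set $F\subseteq F_0$, put $F_1=F_0\setminus F$. Then
$$\Phi(\eta_{F_0,\gamma})=\Phi(\eta_{F,\gamma})+\Phi(\eta_{F_1,\gamma}),$$
and the sets $h(F\cup\gamma F)$ and $h(F_1\cup\gamma F_1)$ are disjoint. By \eqref{located}, at almost every $\omega$ the two terms on the right are never both nonzero on
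the same pair. Hence the coefficients of $\Phi(\eta_{F,\gamma})$ vanish almost everywhere on pairs of diameter greater than $\rho$. By Step 1 they do not vanish almost
everywhere on all pairs. So, by \eqref{located} again, there are $y'\in Y'$ and $\delta\in\Gamma'$ with
$$0<\abs\delta\leq\rho,\qquad y',\ \delta y'\in h(F\cup\gamma F).$$
The bound $\rho$ does not depend on $F$. Let $F$ shrink to a point $y\in F_0$. By compactness, there are such $y'$ and $\delta$ with
$y',\delta y'\in\{h(y),h(\gamma y)\}$. These two points are distinct by freeness, so $h(\gamma y)=(\pm\delta)h(y)$.

Finitely many sets like $F_0$ cover $Y$. Thus $h(\gamma y)=c(\gamma,y)h(y)$, where $c(\gamma,\cdot\,)$ takes only finitely many values. Its level sets are closed, and they
are disjoint by freeness, so it is continuous. The same argument applies to $\Phi^{-1}$, which induces $h^{-1}$. So $h$ is a continuous orbit equivalence. For fixed $y$,
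the map $\gamma\mapsto c(\gamma,y)$ is then a bi-Lipschitz bijection $\Gamma\to\Gamma'$, and comparing growth gives $d=d'$.
\end{proof}

\begin{cor}\label{flip}
Let $\alpha:\Int\to\Tor^2$ be a rotation, and let $T$ be the generator of the action on $X$. Let $(Y,\sigma)$ and $(Y',\sigma')$ be minimal Cantor systems disjoint from
$\alpha$. Then the four conditions of Theorem \ref{intro-thm} are equivalent. The disjointness hypothesis holds for every $\alpha$ if all ergodic measures of $\sigma$ and
$\sigma'$ are weakly mixing, and for almost every $\alpha$ if $\sigma$ and $\sigma'$ are uniquely ergodic.
\end{cor}

\begin{proof}
The space $X$ is connected, and $T$, $\sigma\times T$, $\sigma'\times T$ are minimal, by Proposition \ref{prop-X}. The implications
$(4)\Rightarrow(1)\Rightarrow(2)$ are clear. The implication $(2)\Rightarrow(3)$ follows from Theorems \ref{main} and \ref{Boyle}. Since $T$ is conjugate to $T^{-1}$, we have
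$(3)\Rightarrow(4)$. The last sentence is Lemma \ref{disjoint}.
\end{proof}

\begin{rem}
Let $\sigma_0$ be a uniquely ergodic, weakly mixing minimal Cantor system. By \cite{Ormes}, every weakly mixing transformation of a nonatomic standard probability space has a
uniquely ergodic minimal Cantor model $\sigma$ which is strongly orbit equivalent to $\sigma_0$. By \cite{GPS}, the C*-algebras of all these $\sigma$ are isomorphic. By
Corollary \ref{flip}, the C*-algebra of $\sigma\times T$ determines the transformation up to isomorphism and inversion.
\end{rem}

\begin{rem}
If a simple unital stably finite C*-algebra is $\mathcal Z$-absorbing, then $I=I_0$. By Corollary \ref{I0} this fails for our algebras, so $\mdim(\sigma\times T)>0$ by
\cite{EN-MD0}. A zero-dimensional direct factor does not change the mean dimension, and $X$ is a subsystem of the product of a rotation with the full shift over the
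two-dimensional space $\Sigma$. Hence $0<\mdim(\sigma\times T)=\mdim(T)\leq2$. By \cite{OAI}, the algebras of Theorem \ref{intro-thm} all have the same finite radius of
comparison.
\end{rem}

\begin{rem}
The alphabet $\Sigma$ was chosen for the sake of Step 1. We do not know whether Theorem \ref{main} remains true for the ordinary $2$-sphere, which is closer to the examples of
\cite{GK}. It would also be interesting to have a version for arbitrary amenable groups, in which the C*-algebra would determine the quasi-isometry class of a finitely generated
acting group.
\end{rem}

\end{document}
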